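\documentclass{article}
\usepackage{amsmath,amssymb}

\newcommand{\n}{\noindent}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\A}{\mathbf A}
\newcommand{\PP}{\mathbf P}
\newcommand{\Gm}{\mathbf G_m}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Sha}{\mathrm{Sha}}
\newcommand{\disc}{\mathrm{disc}}

\begin{document}

\title{Lines on cubic surfaces, the Cayley plane and zero-cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
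\maketitle

{\bf Introduction}

\medskip
The Galois group acts on the 27 lines of a smooth cubic surface $S$ through the Weyl group of $\mathsf E_6$. Bayer-Fluckiger and Serre [BS 19] studied the quadratic forms attached to this action. The same action defines a torus $T$ of dimension 7, and Colliot-Th\'el\`ene and Sansuc [CS 81] conjectured that, over a number field, the cohomology of $T$ gives an exact local-global description of the zero-cycles of degree 0 on $S$.

\smallskip
We prove this conjecture for every smooth cubic surface (Theorem 1). It was known for surfaces with a rational line, by Salberger's theorem on conic bundles [Sa 88]. Conjecture (E) on zero-cycles follows for all smooth cubic hypersurfaces of dimension $\geqslant 2$ with a rational point. For rational points, we obtain weak approximation on the Brauer-Manin set up to 2-torsion (Theorem 2), and without restriction for diagonal cubic surfaces with a rational point (Theorem 3). We do not prove the Hasse principle.

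\smallskip
The method is as follows. Twelve points of $S$ define 27 determinants, one for each line. Suitably normalized, they are the coordinates of a point of the Cayley plane, the 16-dimensional homogeneous space of $\mathsf E_6$. Outside codimension 2, the resulting map is a fibration in Grassmannians over a double cover of that space (\S\S2-4). Its twists therefore satisfy a local-global principle, up to a quadratic extension. This settles the prime 3, which conic bundles do not reach (\S5). Rational points are treated in \S6, with the help of an appendix on the closure of $S(k)$.

\bigskip
{\bf \S1. The torus of the 27 lines. Statement of the theorems.}

\medskip
1.1. {\it The characteristic map.}

\smallskip
Let $k$ be a field of characteristic 0, and $S\subset\PP^3$ a smooth cubic surface over $k$. Let $Y$ be the set of lines of $\bar S=S_{\bar k}$, let $A_{27}$ be the corresponding \'etale algebra, and let $S^\circ$ be the complement of the lines. We write $H$ for the class of a plane section, and $h$ for the zero-cycle cut out on $S^\circ$ by a fixed general $k$-line of $\PP^3$. Let $A_0(S)$ be the Chow group of zero-cycles of degree 0.

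The exact sequence $0\to\hat Q\to\Z^Y\to\Pic(\bar S)\to0$ is dual to a sequence of tori
$$1\to T\to R\to Q\to1,$$
where $R$ is the multiplicative group of $A_{27}$. The torus $T$ contains the scalars $\Gm$, and $H^1(k,T)$ is the cokernel of $R(k)\to Q(k)$.

For $n\in\hat Q$, let $g_n$ be a function on $\bar S$ with divisor $\sum n_\ell\ell$. A zero-cycle $z$ of degree 0 on $S^\circ$ defines a point $\nu(z)$ of $Q(k)$, namely $n\mapsto g_n(z)$. Taking its class gives the {\it characteristic map}
$$\Phi:A_0(S)\to H^1(k,T),$$
cf. [Bl 81], [CS 81]. It commutes with base change and with norms. On points, $x\mapsto\Phi(x-x_0)$ is the evaluation of a torsor under $T$. Hence it is locally constant when $k$ is a local field.

\medskip
1.2. Let now $k$ be a number field, and put $S_v=S_{k_v}$. We shall use the following facts.

\smallskip
(1.1) {\it The map $\Phi$ is injective over $k$ and over each $k_v$. The groups $A_0(S_v)$ are finite, and almost all are $0$} ([Bl 81], [CT 83]).

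\smallskip
(1.2) {\it The Poitou-Tate sequence
$$H^1(k,T)\to\textstyle\bigoplus_vH^1(k_v,T)\to\Hom(H^1(k,\Pic\,\bar S),\Q/\Z)$$
is exact. We have $H^1(k,\Pic\,\bar S)=\Br(S)/\Br(k)$, and the second map, composed with $\Phi$, is the Brauer-Manin pairing, up to sign} ([CS 81]).

\smallskip
Let $\Sha^1(k,T)$ be the kernel of the first map in (1.2).

\medskip
\n{\bf Theorem 1.} {\it For every smooth cubic surface $S$ over a number field $k$, the map $\Phi$ identifies the kernel of $A_0(S)\to\bigoplus_vA_0(S_v)$ with $\Sha^1(k,T)$, and the sequence
$$0\to\Sha^1(k,T)\to A_0(S)\to\textstyle\bigoplus_vA_0(S_v)\to\Hom(\Br(S),\Q/\Z)$$
is exact.}

\medskip
Recall that a smooth projective variety $W$ {\it satisfies} (E) if the complex
$$\widehat{\mathrm{CH}_0(W)}\to\widehat{\mathrm{CH}_{0,\A}(W)}\to\Hom(\Br(W),\Q/\Z)$$
is exact; see [HW 16], \S1, for the notation.

\medskip
\n{\bf Corollary.} {\it A smooth cubic hypersurface of dimension $\geqslant2$ over a number field satisfies {\rm(E)} if it has a rational point.}

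\medskip
1.3. Three points $x,y,z$ of $S$ over a field are called {\it collinear} if there is a line over that field which either cuts out the cycle $x+y+z$, or lies in $S$ and contains the three points.

\medskip
\n{\bf Theorem 2.} {\it Assume $S(k)\neq\varnothing$, and let $(x_v)\in S(\A_k)^{\Br}$. For each $v$, let $y_v\in S(k_v)$ be such that $x_v,x_v,y_v$ are collinear. Then $(y_v)$ lies in the closure of $S(k)$.}

\medskip
\n{\bf Theorem 3.} {\it Let $S$ be the surface $aX_1^3+bX_2^3+cX_3^3+dX_4^3=0$ over a number field $k$, with $abcd\neq0$. If $S(k)\neq\varnothing$, then $S(k)$ is dense in $S(\A_k)^{\Br}$.}

\medskip
For cubic surfaces with a rational line, the conclusion of Theorem 3 is due to Salberger and Skorobogatov [SS 91]. Theorem 1 and its corollary are proved in \S5, and Theorems 2 and 3 in \S6.

\bigskip
{\bf \S2. Triples of matrices and the Cayley plane.}

\medskip
In this section, $k$ is algebraically closed.

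\medskip
2.1. {\it Invariants.}

\smallskip
Let $V$ be the space of linear forms on $\PP^2$, with a fixed volume form. Let $\cM$ be the space of linear maps $M:V\to\mathrm M_3(k)$. Given a basis of $V$, such a map is a triple of matrices $M_1,M_2,M_3$. The group $\GL_3\times\GL_3$ acts on $\cM$. Put
$$f_M(\lambda)=\det M(\lambda)\qquad(\lambda\in V).$$
Write a quadratic form $q\in\mathrm{Sym}^2V$ as the determinant of a $2\times2$ matrix $(\mu_{ab})$ of linear forms. The $6\times6$ determinant $\det(M(\mu_{ab}))$ is invariant under the action of $\SL_2\times\SL_2$ on $(\mu_{ab})$. By the first fundamental theorem for three vectors under $\mathrm{SO}_4$, it is a cubic form $\vartheta_M(q)$ in $q$. We have

\smallskip
(2.1) \ $\vartheta_M(\lambda\lambda')=f_M(\lambda)f_M(\lambda')$.

\smallskip
\n Hence $f_M$ determines $\vartheta_M$ up to a multiple of $\disc(q)$. If $M^0$ maps $V$ onto the alternating matrices, then $f_{M^0}=0$ and $\vartheta_{M^0}$ is a non-zero multiple of $\disc$, cf. [DD 12], \S2. Finally, put
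$$\delta(M)=\det\begin{pmatrix}0&M_3&-M_2\\-M_3&0&M_1\\M_2&-M_1&0\end{pmatrix}.$$
When $M_1=1$, this is $\pm\det(M_2M_3-M_3M_2)$; thus $\delta\neq0$. Transposing the matrices $M_i$ fixes $f_M$ and $\vartheta_M$, and changes the sign of $\delta$.

Let $\cR$ be the ring of invariants of $\SL_3\times\SL_3$ on $\cM$. By a theorem of Teranishi and Domokos ([DD 12], \S1, formula (1)), $\cR$ is free, with basis 1 and an element of degree 9, over a polynomial ring $\cP$ in eleven variables: the ten coefficients of $f_M$, and an invariant of degree 6. Evaluating at $M^0$ shows that the last one may be taken to be $\vartheta_M(q)$, for any fixed non-degenerate $q$. Since transposition fixes $\cP$, we get:

\smallskip
(2.2) {\it We have $\cR=\cP\oplus\cP\delta$ and $\delta^2\in\cP$. The involution of the double cover $\Spec\cR\to\Spec\cP$ is transposition.}

\smallskip
If all the $M(\lambda)$ map a subspace of dimension 1 or 2 into one subspace of the same dimension, then $f_M$ is reducible or zero. Hence, when $f_M$ is irreducible, $M$ is a stable point and its only endomorphisms are the scalars. By Luna's slice theorem:

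\smallskip
(2.3) {\it Over the open set where $f_M$ is irreducible, $\cM\to\Spec\cR$ is smooth and surjective, and its fibers are the orbits of $\SL_3\times\SL_3$.}

\medskip
2.2. {\it The Cayley plane.}

\smallskip
Consider the triples $(e,B,c)$, where $e,c\in k^6$ and $B$ is an alternating $6\times6$ matrix. Let $B^\#$ be the alternating matrix of the partial derivatives of the Pfaffian of $B$. The {\it Cayley plane} is the singular locus in $\PP^{26}$ of Cartan's cubic $\mathrm{Pf}(B)-{}^teBc$. Its equations are

\smallskip
(2.4) \ $Be=0,\quad Bc=0,\quad B^\#=e\wedge c$.

\smallskip
\n It has dimension 16, and is homogeneous under $\mathsf E_6$. Its sections by the 27 coordinate hyperplanes are distinct irreducible Schubert divisors. Where $e\neq0$, the equation $Bc=0$ follows from the other two.

Let $\pi:S\to\PP^2$ be one of the 72 contractions of six disjoint lines, and let $P_1,\dots,P_6\in V^*$ represent their images. Put $\lambda_{ij}=P_i\wedge P_j\in V$ and $[ijm]=\lambda_{ij}(P_m)$. Let $q_j$ be an equation of the conic through the five points other than $P_j$. The 27 lines are the six exceptional lines and the proper transforms of the curves $\lambda_{ij}=0$ and $q_j=0$. We match them with the coordinates $e_i$, $B_{ij}$, $c_j$. The monomials of Cartan's cubic then correspond to the 45 triangles, so that $T$ preserves the Cayley plane.

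For $M\in\cM$, let $d(M)\in k^Y$ be the vector with coordinates
$$1,\qquad f_M(\lambda_{ij}),\qquad\vartheta_M(q_j).$$

\n{\bf Proposition 1.} {\it After multiplying its coordinates by suitable non-zero constants, $d$ induces an isomorphism of $\Spec\cP$ onto the variety defined by $(2.4)$ and $e=(1,\dots,1)$.}

\medskip
\n{\it Proof.} Let $\varphi$ be a cubic form on a 2-dimensional space with alternating form $\{\,,\}$, and let $u_1,\dots,u_5$ be pairwise independent vectors. Lagrange's interpolation formula gives

\smallskip
(2.5) \ $\sum_s\varphi(u_s)\big/\prod_{t\neq s}\{u_s,u_t\}=0$.

\smallskip
\n Put
$$B_{ij}=f_M(\lambda_{ij})\Big/\prod_{m\neq i,j}[ijm],\qquad c_j=\vartheta_M(q_j)/\disc(q_j).$$
The matrix $B$ is alternating. Applying (2.5) to the lines through $P_i$ gives $Be=0$, with $e=(1,\dots,1)$. A cubic form vanishing at the 15 points $\lambda_{ij}$ vanishes on six lines, hence is 0. Thus $f_M\mapsto B$ is an isomorphism onto the 10-dimensional space of alternating matrices with $Be=0$.

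Now apply (2.5) to $\vartheta_M$ on the pencil of conics through $P_1,\dots,P_4$, and to
$$u_1=\lambda_{12}\lambda_{34},\quad u_2=\lambda_{13}\lambda_{42},\quad u_3=\lambda_{14}\lambda_{23},\quad u_4=q_5,\quad u_5=q_6.$$
We have $u_1+u_2+u_3=0$. The linear forms $\{u,q_5\}$ and $\{u,q_6\}$ are proportional to $u(P_6)$ and $u(P_5)$. Hence the first three denominators are a common multiple of $u_s(P_5)u_s(P_6)$. By (2.1), the quotients $\vartheta_M(u_s)/u_s(P_5)u_s(P_6)$ are
$$\Pi B_{12}B_{34},\quad\Pi B_{13}B_{42},\quad\Pi B_{14}B_{23},\qquad\text{where }\Pi=[123][124][134][234].$$
Their sum is $\Pi B^\#_{56}$. Thus $B^\#_{56}$ is a linear combination of $c_5$ and $c_6$ with non-zero constant coefficients. At $M^0$ we have $B=0$ and $c_5=c_6\neq0$, so these coefficients are opposite. By symmetry,
$$B^\#_{ij}=\kappa_{ij}(c_j-c_i),\qquad\kappa_{ij}=\kappa_{ji}\neq0.$$
Since $Be=0$, we have $B^\#=e\wedge c'$, where $c'\in k^6/ke$ takes a dense set of values. Hence $B^\#_{ij}+B^\#_{jm}+B^\#_{mi}=0$, and this is the only linear relation between these three functions. It follows that the $\kappa_{ij}$ are all equal. After rescaling $c$, we get (2.4). Finally, $(B,c_1)$ is a system of coordinates on both varieties.

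\bigskip
{\bf \S3. Twelve points on a cubic surface.}

\medskip
3.1. {\it The $27$ determinants.}

\smallskip
The field $k$ is again arbitrary of characteristic 0. For $\ell\in Y$, the space $H^0(\cO(2H+\ell))$ has dimension 12, and the higher cohomology vanishes. Choose bases of these spaces which are permuted by the Galois group, and view their elements as sections of $\cO(2H)$ over $S^\circ$. If $Z$ consists of 12 distinct points of $S^\circ$, let $\theta_\ell(Z)$ be the determinant of the values of the basis at $Z$. The $\theta_\ell(Z)$ are defined up to a common factor.

Let $\cH$ be the variety of the $Z$ for which some $\theta_\ell(Z)$ is non-zero. It is open in the Hilbert scheme $\mathrm{Hilb}^{12}(S)$, and we have a $k$-morphism
$$\theta:\cH\to\PP(A_{27}).$$

Let $Z\in\cH$. Since $Z$ lies on no quadric, $W_Z=H^1(I_Z(2H))$ has dimension 2. By Serre duality, its dual is $\Ext^1(I_Z(2H),\cO(-H))$. We thus have a universal extension

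\smallskip
(3.1) \ $0\to W_Z\otimes\cO(-H)\to E_Z\to I_Z(2H)\to0$,

\smallskip
\n whose construction works in families. The sheaf $E_Z$ is torsion-free of rank 3, locally free outside $Z$, and {\it acyclic}: all its cohomology groups vanish. Conversely, an acyclic extension of $I_Z(2H)$ by $\cO(-H)^2$ is the universal one.

Since $\cO(\ell-H)$ and $E_Z$ are acyclic, we have

\smallskip
(3.2) \ $R\Gamma(I_Z(2H+\ell))\simeq R\Gamma(E_Z(\ell))\simeq R\Gamma(\ell,E_Z|_\ell(-1))$.

\smallskip
\n Hence $\theta_\ell(Z)\neq0$ if and only if $E_Z$ is trivial on $\ell$.

\medskip
\n{\it Remark.} For general $Z$, the sheaf $E_Z(H)$ is an Ulrich bundle of rank 3, cf. [CH 12]. Vector bundles were applied to zero-cycles on cubic surfaces by Voisin [Vo 25].

\medskip
3.2. {\it Resolutions.}

\smallskip
In 3.2 and 3.3 we work over $\bar k$, and fix $\pi$ as in \S2.2. Put $\cO(L)=\pi^*\cO(1)$ and $\cG=\pi^*\Omega^1(1)$. The sheaves $\cO(-L)$, $\cG$ and $\cO(\pm(H-L))$ are acyclic.

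The bundle $\cG(H)$ has a 3-dimensional space of sections, and is generated by it. Indeed, these sections are the linear syzygies of the cubics through the $P_i$. They form the classical $3\times3$ matrix whose determinant is the equation of $S$ ([Do 12], \S9.3), and this matrix has rank 2 at every point of the smooth surface $S$.

We have $\Hom(\cO(-1),\Omega^1(1))=V^*$. Hence $M\in\cM$ defines a complex $\cO(-1)^3\to\Omega^1(1)^3$ on $\PP^2$. Let $E_M$ denote its cokernel, and also the pull-back of that cokernel to $S$. The map drops rank at a point only if the $M(\lambda)$, with $\lambda$ vanishing at that point, have a common kernel. So $E_M$ is locally free when $f_M$ is irreducible.

The twists of the complex by $\cO(-2)$ and $\cO(-1)$ have cohomology only in degree 1, equal to $k^3$. Multiplication by $\lambda\in V$ maps the first of these spaces to the second by $M(\lambda)$. Conversely:

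\smallskip
(3.3) {\it A torsion-free acyclic sheaf $E$ of rank $3$ on $\PP^2$, trivial on some line, is isomorphic to $E_M$, where $M$ is the multiplication $H^1(E(-2))\to H^1(E(-1))$.}

\smallskip
\n Indeed, restriction to the line shows that $E(-1)$ and $E(-2)$ have only $H^1$, of dimension 3. Beilinson's spectral sequence ([OSS 80], II.3) then gives the resolution.

\smallskip
Consider the affine space of the maps
$$(M,N):\ \mathcal A=\cO(-L)^3\oplus\cO(-H)^2\longrightarrow\mathcal B=\cG^3.$$
Let $\cU$ be the open set where the rank drops only at finitely many points. For $(M,N)\in\cU$, the cokernel is $I_Z(2H)$, and $Z$ has length 12 since the Euler characteristic of the cokernel is $-2$. This gives a morphism $\cU\to\mathrm{Hilb}^{12}(S)$. When $Z\in\cH$, we have $E_Z\simeq E_M$.

Let $\cH_\pi\subset\cH$ be the open set where $\theta_\ell\neq0$ for the six exceptional lines and for at least one of the lines $\lambda_{ij}=0$. Let $\cU_\pi$ be its inverse image in $\cU$.

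\medskip
\n{\bf Lemma 1.} (a) {\it The complement of $\cU$ has codimension $\geqslant2$.}

(b) {\it If $f_M$ is irreducible, then $(M,N)\in\cU_\pi$ for general $N$.}

(c) {\it The map $\cU_\pi\to\cH_\pi$ is smooth and surjective, with irreducible fibers.}

\medskip
\n{\it Proof.} (a) The bundle $\mathcal A^*\otimes\mathcal B$ is generated by its sections. Hence the pairs formed by a map and a point where it drops rank make up an irreducible variety, of the same dimension as the space of maps. It dominates that space, because $Z$ has length $12>0$. The infinite fibers thus lie over a set of codimension $\geqslant2$.

(b) The bundle $E_M(H)$ is generated by its sections, and these come from $\cG(H)^3$. By Bertini's theorem, two general sections are dependent on a reduced finite subset of $S^\circ$. The bundle $E_M$ is trivial on the exceptional lines. It is trivial on the line $\lambda_{ij}=0$ if $f_M(\lambda_{ij})\neq0$, and this holds for some $i,j$.

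(c) If $Z\in\cH_\pi$, the sheaf $E_Z$ is trivial on the exceptional lines, hence comes from $\PP^2$. By (3.3) it is some $E_M$. The map $\cO(-H)^2\to E_Z$ of (3.1) lifts to $\cG^3$, since $\cO(H-L)$ is acyclic. This proves surjectivity.

We have $\Ext^i(\mathcal B,\mathcal A)=0$ for all $i$, and $\Ext^1(\mathcal A,\mathcal A)=\Ext^1(\mathcal B,\mathcal B)=0$. The first vanishing shows that the fibers are the orbits of the connected group $\mathrm{Aut}(\mathcal A)\times\mathrm{Aut}(\mathcal B)$. Together, they show that both maps
$$\Hom(\mathcal A,\mathcal B)\to\Hom(\mathcal A,I_Z(2H))\to\Ext^1(I_Z,I_Z)$$
are surjective. Their composite is the tangent map.

\medskip
3.3. {\it Comparison of the determinants.}

\medskip
\n{\bf Lemma 2.} {\it For $n\in\hat Q$, the rational functions
$$\prod_{z\in Z}g_n(z)\cdot\prod_\ell\theta_\ell(Z)^{n_\ell}\qquad\text{and}\qquad\prod_\ell d_\ell(M)^{n_\ell}$$
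on $\cU$ differ by a constant factor. On $\cU_\pi$, $\theta_\ell$ and $d_\ell$ have the same divisor.}

\medskip
\n{\it Proof.} Let $D_\ell$ be the divisor of $\mathrm{Hilb}^{12}(S)$ defined by the determinant of
$$H^0(\cO(2H+\ell))\to H^0(\cO_Z(2H+\ell)).$$
The divisor of $\theta_\ell$ is $D_\ell$ minus the divisor of the $Z$ which meet $\ell$. Hence the first function has divisor $\sum n_\ell D_\ell$.

The divisor $D_\ell$ depends only on the perfect complex $R\Gamma(I_Z(2H+\ell))$, cf. [KM 76]. Over $\cU$, the argument of (3.2) identifies this complex with the cohomology on $\PP^2$ of $[\cO(-1)^3\to\Omega^1(1)^3]\otimes R\pi_*\cO_\ell(-1)$. If $\ell$ is exceptional, this is 0. Otherwise, $\pi_*\cO_\ell(-1)$ is the cokernel of $\lambda_{ij}:\cO(-2)\to\cO(-1)$, or of a matrix $(\mu_{ab}):\cO(-2)^2\to\cO(-1)^2$ with determinant $q_j$. The complex is then given by the matrix $M(\lambda_{ij})$, or by $(M(\mu_{ab}))$.

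In all cases, the pull-back of $D_\ell$ is the divisor of $d_\ell(M)$. By Lemma 1 (a), the units of $\cU$ are constant. The lemma follows.

\bigskip
{\bf \S4. Twists.}

\medskip
4.1. Let $\alpha\in H^1(k,T)$, and let $a\in Q(k)$ represent it. Let $\cY_\alpha$ be the $k$-variety of the pairs
$$(Z,r)\in\cH\times(R/\Gm)\quad\text{such that}\quad\nu(Z-4h)=a\,\bar r,$$
where $\bar r$ is the image of $r$ in $Q$. It is a torsor over $\cH$ under $T/\Gm$, hence is smooth and geometrically integral. For every extension $F$ of $k$:

\smallskip
(4.1) {\it A point $Z\in\cH(F)$ lifts to $\cY_\alpha(F)$ if and only if $\Phi(Z-4h)=\alpha_F$.}

\smallskip
Define $\Theta:\cY_\alpha\to\PP(A_{27})$ by $\Theta(Z,r)=r\cdot\theta(Z)$, and let $X$ be the closure of its image.

\medskip
\n{\bf Theorem 4.} (a) {\it The variety $X$ is a $k$-form of the Cayley plane.}

(b) {\it There is an open set $X'\subset X$, with complement of codimension $\geqslant2$, over which $\Theta$ factors as
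$$\cY'=\Theta^{-1}(X')\longrightarrow\tilde X\longrightarrow X'.$$
The first map is smooth and surjective, with geometrically irreducible fibers. The second one is finite of degree $2$, and $\tilde X$ is smooth.}

(c) {\it To each geometric point $b$ of $\tilde X$ corresponds a simple vector bundle $E_b$. The fiber over $b$ projects bijectively onto the set of the $Z\in\cH$ with $E_Z\simeq E_b$. That set is in bijection with a dense open subset of the Grassmannian of planes in the $9$-dimensional space $H^0(E_b(H))$.}

(d) {\it Let $\iota$ be the involution of $\tilde X$ over $X'$. If $\Hom(E_b,\cO)\neq0$, then $\iota b=b$. Otherwise, $E_{\iota b}$ is the dual of $E_b$.}

\medskip
\n{\it Proof.} We work first over $\bar k$, with a fixed $\pi$. By Lemma 2, there is a constant $\rho\in R(\bar k)$ such that, on $\cU_\pi\times_\cH\cY_\alpha$,
$$\Theta=\tau\cdot\rho\cdot d(M),$$
where $\tau$ is a morphism to $T/\Gm$. Since $\tau$ is equivariant, it identifies $\cU_\pi\times_\cH\cY_\alpha$ with $\cU_\pi\times T/\Gm$. We rescale the coordinates so as to remove $\rho$ and the constants of Proposition 1.

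The classes of $L$ and of the exceptional lines form a basis of $\Pic(\bar S)$. This gives a decomposition $T/\Gm=T'\times\Gm$. The torus $T'\simeq\Gm^5$ acts simply transitively on the points $(e_1:\dots:e_6)$ with all $e_i\neq0$. An element $s$ of the last factor acts on $(e,B,c)$ with weights $0,1,2$; its effect on $d(M)$ is that of $M\mapsto s^{1/3}M$.

By Proposition 1, the open set $X_\pi$ of the Cayley plane where all $e_i\neq0$ is $T'\times\Spec\cP$. The map $\Theta$, pulled back to $\cU_\pi\times T'\times\Gm$, is the composite

\smallskip
(4.2) \ $(M,N,t,s)\mapsto(t,[s^{1/3}M])\in T'\times\Spec\cR\longrightarrow T'\times\Spec\cP=X_\pi$.

\smallskip
\n Let $X'_\pi\subset X_\pi$ be the open set where $f$ is irreducible. Over it, the first map of (4.2) is smooth and surjective, with irreducible fibers, by (2.3) and Lemma 1 (b). This proves (a).

Reducible ternary cubics have codimension 2. Each coordinate divisor of $X$ meets some $X_\pi$, since each line is avoided by some set of six disjoint lines. Hence the union $X'$ of the 72 sets $X'_\pi$ has a complement of codimension $\geqslant2$. Note that $\Theta^{-1}(X'_\pi)$ lies over $\cH_\pi$, and consists of the $(Z,r)$ such that $E_Z\simeq E_M$ with $f_M$ irreducible. In particular, $X'$ is defined over $k$.

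Let $\tilde X$ be the normalization of $X'$ in the algebraic closure of $k(X)$ in $k(\cY_\alpha)$. The map $\cY'\to X'$ factors through it, over $k$. By Lemma 1 (c) and (4.2), the part of $\tilde X_{\bar k}$ above $X'_\pi$ is the corresponding open subset of $T'\times\Spec\cR$. The assertions of (b) now follow from those just proved for (4.2), together with Lemma 1 (c) and (2.2).

If $b=(t,[M])$, put $E_b=E_M$. It is simple, since $M$ is stable. By (4.2), a point $Z$ lies under the fiber over $b$ if and only if its matrix is in the $\GL_3\times\GL_3$-orbit of $M$, that is, if and only if $E_Z\simeq E_M$. The element $r$ is then unique, because $T/\Gm$ acts freely on $X'_\pi$. By (3.1), such a $Z$ determines, and is determined by, a plane in $H^0(E_M(H))$. A general plane occurs, by Lemma 1 (b). This proves (c).

The cohomology of the dual bundle $E_M^*$ is computed by
$$\Hom(\Omega^1(1)^3,\cO)\to\Hom(\cO(-1)^3,\cO),$$
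which is the map $\varphi\mapsto\varphi\wedge M$ from $(V^*)^3$ to $(\Lambda^2V^*)^3$. Its determinant is $\pm\delta(M)$. If $\delta(M)=0$, then $\Hom(E_M,\cO)\neq0$, and $\iota b=b$ by (2.2). If $\delta(M)\neq0$, then $E_M^*$ is acyclic. By (3.3) and Serre duality, its matrix is the transpose of $M$. This proves (d).

\medskip
\n{\it Remark.} Serganova and Skorobogatov [SeS 07] embedded the universal torsor of $S$ itself in the cone over the Cayley plane. The image has codimension 8. What matters here is that $\Theta$ is dominant.

\medskip
4.2. {\it The Brauer class.}

\smallskip
Let $F$ be an extension of $k$, and $b\in\tilde X(F)$. By (c), the simple bundle $E_b$ is isomorphic to its Galois conjugates. The obstruction to descending it to $F$ is a class $\gamma(b)\in\Br(F)$. Up to sign, it is the class of the Severi-Brauer variety $\PP(H^0(E_b(H)))$, so that $9\gamma(b)=0$. By (c) and (d):

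\smallskip
(4.3) {\it The fiber of $\cY'$ over $b$ has an $F$-point if and only if $\gamma(b)=0$. In that case it is $F$-birational to a Grassmannian, and $\gamma(\iota b)=0$.}

\medskip
4.3. {\it A local-global principle.}

\medskip
\n{\bf Theorem 5.} {\it Let $k$ be a number field. If $\cY_\alpha(k_v)\neq\varnothing$ for all $v$, then $\cY_\alpha$ has a point $y$ over a quadratic \'etale $k$-algebra $K$.

Moreover, let $\Sigma_0$ be a finite set of finite places. For $v\in\Sigma_0$, let $U_v\subset\cY_\alpha(k_v)$ be an open set which contains a point of $\cY'$ lying over a fixed point of $\iota$. Then $K$ may be chosen split at each $v\in\Sigma_0$, with both local components of $y$ in $U_v$.}

\medskip
\n{\it Proof.} The variety $X$ is projective and homogeneous under a group of type $\mathsf E_6$, and it has local points everywhere. By Harder's theorem ([Ha 68], Satz 4.3.3), it has a $k$-point. Hence it contains an open cell $k$-isomorphic to $\A^{16}$. Put $\Omega=\A^{16}\cap X'$.

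Choose a non-empty finite set $\Sigma\supset\Sigma_0$ of finite places such that the two maps of Theorem 4 (b), restricted above $\Omega$, extend with the same properties over the ring of $\Sigma$-integers. By the Lang-Weil estimates, we may enlarge $\Sigma$ so that every fiber of the first map over a point with values in a finite field has a rational point.

For $v\in\Sigma$, choose $b_v\in\tilde X(k_v)$ above $\Omega$, with $b_v\neq\iota b_v$, and points $y_v,y'_v\in\cY'(k_v)$ above $b_v$ and $\iota b_v$. This is possible by (4.3), since $\cY_\alpha(k_v)$ is Zariski dense. For $v\in\Sigma_0$, we may take $y_v,y'_v\in U_v$. Indeed, the image of $U_v\cap\cY'(k_v)$ in $\tilde X(k_v)$ is a neighborhood of a fixed point of $\iota$, so it meets its transform by $\iota$ in a non-empty open set.

The complement of a closed set of codimension $\geqslant2$ in affine space satisfies strong approximation off any one place (Cao-Xu and Wei; see [HW 16], Lemma 1.8). Taking that place to be archimedean, we find a $\Sigma$-integral point $\xi$ of $\Omega$ close to the image of $b_v$ for every $v\in\Sigma$. The fiber of $\tilde X$ over $\xi$ is the spectrum of a quadratic \'etale algebra $K$, split at $\Sigma$. Let $b\in\tilde X(K)$ be the corresponding point.

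We claim that $\gamma(b)$ vanishes at each place $w$ of $K$. If $w$ is above $v\in\Sigma$, the fiber over $b$ has a $K_w$-point close to $y_v$ or to $y'_v$, by the implicit function theorem. If $w$ is any other finite place, $b$ is integral at $w$, since $\tilde X\to X'$ is finite. The fiber then has a $K_w$-point by Hensel's lemma. If $w$ is archimedean, we use $9\gamma(b)=0$.

Hence $\gamma(b)=0$. By (4.3), the fiber over $b$ is smooth and $K$-rational. It therefore has $K$-points, and satisfies weak approximation.

\medskip
\n{\it Remark.} The last three paragraphs are the fibration method in the case where all fibers of codimension 1 are split, cf. [Sk 90].

\bigskip
{\bf \S5. Proof of Theorem 1.}

\medskip
5.1. {\it Two lemmas.}

\medskip
\n{\bf Lemma 3.} {\it Let $F$ be a local field containing $k$, and let $z$ be an effective zero-cycle of degree $3$ on $S_F$. Then $\Phi(z-h)=\Phi(Z-4h)$ for some $Z\in\cH(F)$.}

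\medskip
\n{\it Proof.} Write $z+3h$ as a sum of closed points, with repetitions. Move each of them slightly among the points of $S$ with values in its residue field. This does not change the image under $\Phi$. The cycles so obtained are Zariski dense in $\mathrm{Sym}^{12}S$, so one of them lies in $\cH$.

\medskip
\n{\bf Lemma 4.} {\it Let $F$ be an extension of $k$. Every element of $A_0(S_F)$ has a multiple, by an integer prime to $3$, which is a linear combination of norms $N_{F'/F}(z-h)$, with $F'/F$ finite and $z$ effective of degree $3$ on $S_{F'}$.}

\medskip
\n{\it Proof.} After an extension of degree prime to 3, we may assume that the support of the given cycle is split by a Galois extension whose group is a 3-group. A closed point of degree $3^m>1$ is then the norm of a point of degree 3 over a subfield of its residue field. The rational points occur with a total multiplicity divisible by 3, so their contribution is a linear combination of effective cycles of degree 3. Since the total degree is 0, the lemma follows.

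\medskip
5.2. {\it The main step.}

\medskip
\n{\bf Proposition 2.} {\it Let $k$ be a number field. If $\alpha\in H^1(k,T)$ is such that $\alpha_v\in\Phi(A_0(S_v))$ for all $v$, then $\alpha\in\Phi(A_0(S))$.}

\medskip
\n{\it Proof.} A cubic surface with a rational line is a conic bundle over $\PP^1$, and Theorem 1 holds for it by [Sa 88]. By (1.2), so does the proposition. Applying this over each factor of $A_{27}$ and taking norms, we get $27\alpha\in\Phi(A_0(S))$. It remains to show that $m\alpha\in\Phi(A_0(S))$ for some $m$ prime to 3.

Call a class over a local field $F$ {\it representable} if it is $\Phi(Z-4h)$ for some $Z\in\cH(F)$. The class 0 is representable, by Lemma 3. By (4.1), Theorem 5 and a norm:

\smallskip
(5.1) {\it Let $K$ be a finite extension of $k$. If $\beta\in H^1(K,T)$ is representable at every place, then $2\beta\in\Phi(A_0(S_K))$.}

\smallskip
Let $\Sigma$ be the finite set of places where $\alpha_v\neq0$. Replace $\alpha$ by a multiple prime to 3. By Lemmas 3 and 4, we may assume that the places of $\Sigma$ are finite, and that for $v\in\Sigma$
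$$\alpha_v=\sum_iN_{F_{v,i}/k_v}(\beta_{v,i}),$$
with $\beta_{v,i}\in H^1(F_{v,i},T)$ representable. No signs are needed, since these groups are finite.

We now use an auxiliary field, as in [Li 13]. By Krasner's lemma and Hilbert's irreducibility theorem, there is a finite extension $K/k$, linearly disjoint from the splitting field of the 27 lines, such that for each $v\in\Sigma$ the algebra $K\otimes k_v$ is the product of the $F_{v,i}$ and of some copies of $k_v$. Put $\beta_w=\beta_{v,i}$ at the places $w$ of $K$ given by the $F_{v,i}$, and $\beta_w=0$ at all other places.

Every $c\in H^1(K,\Pic\,\bar S)$ is the restriction of some $c_0\in H^1(k,\Pic\,\bar S)$. Hence
$$\sum_w\langle\beta_w,c\rangle=\sum_v\langle\alpha_v,c_0\rangle=0.$$
By (1.2), the $\beta_w$ come from a class $\beta\in H^1(K,T)$. The class $\alpha-N_{K/k}\beta$ is locally trivial. Applying (5.1) to $\beta$ and to $\alpha-N_{K/k}\beta$, we get $2\alpha\in\Phi(A_0(S))$.

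\medskip
5.3. {\it End of the proof.}

\smallskip
By Proposition 2, $\Sha^1(k,T)$ is contained in $\Phi(A_0(S))$. With (1.1), this gives the first assertion of Theorem 1.

Let $(z_v)$ be orthogonal to $\Br(S)$. By (1.2), the $\Phi(z_v)$ are the local components of a global class. By Proposition 2, that class is $\Phi(z)$ for some $z\in A_0(S)$. By (1.1), $z$ maps to $(z_v)$.

\medskip
5.4. {\it Proof of the corollary.}

\smallskip
Let $p$ be a rational point. Consider first a surface. An element of $\widehat{\mathrm{CH}_{0,\A}}$ orthogonal to $\Br(k)$ has local degrees which all come from one $d\in\hat\Z$. After subtracting $d\cdot p$, it lies in the finite group $\bigoplus_vA_0(S_v)$, and Theorem 1 applies.

In higher dimension, take a general pencil of hyperplane sections through $p$. Its smooth members have a rational point, hence satisfy (E) by induction. The theorem of Harpaz and Wittenberg ([HW 16], Theorem 1.3 and the refinements stated after it) says that (E) passes from the fibers over a dense open subset of $\PP^1$ to the total space, when the generic fiber is rationally connected. Since (E) is a birational invariant, this concludes the proof.

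\bigskip
{\bf \S6. Rational points.}

\medskip
In this section, $k$ is a number field and $S(k)\neq\varnothing$. Then $S$ is $k$-unirational [Ko 02], so $S(k)$ is Zariski dense. We fix a finite set $\Sigma$ of places, containing a finite one.

\medskip
6.1. {\it Admissible equivalence.}

\smallskip
Following Manin [Ma 74], an equivalence relation on $S(k_v)$ is {\it admissible} if, in a collinear triple, the classes of two points determine the class of the third. The next statement is proved in the Appendix.

\medskip
\n{\bf Proposition 3.} {\it For $v\in\Sigma$, there is an admissible equivalence relation on $S(k_v)$, with open classes and invariant under $\mathrm{Aut}_k(S)$, such that the closure of $S(k)$ in $\prod_{v\in\Sigma}S(k_v)$ is a union of products of classes.}

\medskip
Let $\Lambda_v$ be the finite set of classes. Collinearity defines a commutative law $x\circ y$ on it, with $x\circ(x\circ y)=y$. Put $t(x)=x\circ x$. Then:

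\smallskip
(6.1) {\it We have $t(t(x))=t(x)$. If $v$ is archimedean, $t$ is constant.}

\smallskip
\n For the first assertion, take $x$ general in its class, and $u$ general on the curve cut out by the tangent plane at $x$. The tangent to that curve at $u$ meets it again at a point $u'$, whose class is both $t(u)$ and $t(x)$. For the second one, note that $S(k_v)$ has at most two connected components, so $|\Lambda_v|\leqslant2$.

\medskip
6.2. {\it From twelve points to four.}

\smallskip
Let $F$ be a completion of $k$. Let $z_1,z_2,z_3\in S(F)$ and $z_4\in S(k)$ be general, in the sense that $(z_1,\dots,z_4)$ lies in a suitable dense open subset of $S^4$. Put
$$E_0=I_{z_1}\oplus I_{z_2}\oplus I_{z_3}.$$
This sheaf is acyclic, and trivial on the lines. Two general sections of $E_0(H)$ form a $3\times2$ matrix of linear forms, whose minors define a twisted cubic $\Gamma$. The cokernel of $\cO(-H)^2\to E_0$ is $I_{Z_0}(2H)$, where
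$$Z_0=z_1+z_2+z_3+\Gamma\cdot S.$$
Thus $Z_0\in\cH(F)$ and $E_{Z_0}=E_0$. The cycle $Z_0-4h$ is rationally equivalent to $z_1+z_2+z_3-h$.

\medskip
\n{\bf Lemma 5.} {\it Every neighborhood of $Z_0$ in $\cH(F)$ contains a point $Z$ such that $\Hom(E_Z,\cO)\neq0$, and $E_Z$ is geometrically an $E_M$ with $f_M$ irreducible.}

\medskip
\n{\it Proof.} Let $\mathcal D$ be the scheme of the pairs $(Z,\varphi)$, with $\varphi\in\Hom(E_Z,\cO)$. Let $\varphi_0:E_0\to\cO$ be the sum of the three inclusions.

Over $\bar F$, fix $\pi$; we have $Z_0\in\cH_\pi$. The pull-back of $\mathcal D$ to $\cU_\pi$ is defined by $\varphi\wedge M=0$, with $\varphi=(\varphi_1,\varphi_2,\varphi_3)\in(V^*)^3$. For $\varphi_0$, the $\varphi_i$ represent the points $\pi(z_i)$, hence form a basis of $V^*$. When the $\varphi_i$ form a basis, the equation says that the entries of $M$ are
$$M_{ij}=\sum_ms_{ijm}\varphi_m,\qquad\text{with }s_{ijm}=s_{mji}.$$
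This part of the pull-back is thus open in a vector bundle over $\GL_3$. It is smooth and irreducible. It contains points with $f_M$ irreducible: take for $s_{ijm}$ the third derivatives of a general cubic form, so that $f_M$ is its Hessian, and use Lemma 1 (b).

By Lemma 1 (c), $\mathcal D$ is smooth at $(Z_0,\varphi_0)$, and $f_M$ is irreducible on a dense open subset of the component through that point. The $F$-points close to $(Z_0,\varphi_0)$ are Zariski dense in this component. The lemma follows.

\medskip
Let $U=H^0(I_{z_4}(H))$, and let $\cF$ be the kernel of $U\otimes\cO\to I_{z_4}(H)$. It is a vector bundle of rank 2, defined over $k$. For $i>0$ and $z\neq z_4$, we have
$$\Ext^i(\cF,I_z)=\Ext^{i+1}(I_{z_4}(H),I_z)=0,$$
since $I_z$ is acyclic and $\Ext^2(I_{z_4}(H),I_z)$ is dual to $\Hom(I_z,I_{z_4})=0$. Hence the spaces $\Hom(\cF,E_Z)$ form a vector bundle over an open subset of $\cH$ which contains $Z_0$.

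Evaluation at $z_1,z_2,z_3$ identifies $U\otimes\cO$ with $\cO^3$. It gives an injection $\psi_0:\cF\to E_0$, with cokernel $I_{z_1+z_2+z_3+z_4}(H)$. For $(Z,\psi)$ in a Zariski neighborhood of $(Z_0,\psi_0)$, the cokernel of $\psi$ is therefore $I_{Z'}(H)$, where $Z'$ consists of four non-coplanar points. The map $(Z,\psi)\mapsto Z'$ is a morphism, defined over $k$.

\medskip
6.3. {\it From four points to one.}

\smallskip
We use the nets of quadrics introduced by Alexeev and Schreieder [AS 26] in their proof of the Cassels-Swinnerton-Dyer conjecture. We need to compute the result in one case.

Take the points $z_1,\dots,z_4$ of $Z'$ as coordinate vertices. Let $C$ be the equation of $S$, and $a_{ij}$ the coefficient of $X_i^2X_j$ in it. Consider the alternating matrices $u=(u_{ij})$ such that

\smallskip
(6.2) \ $\sum_ja_{ij}u_{ij}=0$ \ for $i=1,\dots,4$.

\smallskip
\n They form a subspace of $\Lambda^2\bar k^4$ which depends only on $Z'$. By (6.2), the $i$-th row of $u$ is a tangent vector to $S$ at $z_i$. A quadric $\sum q_{ij}X_iX_j$ through $Z'$ contains these four tangent vectors if $\sum_jq_{ij}u_{ij}=0$ for all $i$, where $q_{ij}=q_{ji}$. The sum of these four conditions is 0.

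Suppose that the rows of $u$ are non-zero, and that these quadrics form a net $\langle q_1,q_2,q_3\rangle$ with finite base scheme. That scheme has length 8, so it is the union of the four tangent vectors, and lies in $S$. Hence
$$C=l_1q_1+l_2q_2+l_3q_3,$$
with unique linear forms $l_i$. If they are independent, their common zero is a point $r(Z',u)$ of $S$, which does not depend on the basis of the net.

\medskip
\n{\bf Lemma 6.} {\it For general $z_1,\dots,z_4$, the solutions of $(6.2)$ form a plane, and those with $u_{12}=0$ form a line. For a generator $u_0$ of that line, the above conditions are satisfied, and
$$r(Z',u_0)=r_1\circ r_2,\qquad r_i=z_i'\circ(z_3\circ z_4).$$
Here $\circ$ denotes the third point of a chord, and $z'_i$ is the residual point of the tangent to $S$ at $z_i$ in the plane $z_iz_3z_4$.}

\medskip
\n{\it Proof.} All the $a_{ij}$ are non-zero. If $u_{12}=0$, the first two equations give $(u_{13},u_{14})=s_1(a_{14},-a_{13})$ and $(u_{23},u_{24})=s_2(a_{24},-a_{23})$. The last two determine $u_{34}$, and impose
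$$s_1\Delta_1+s_2\Delta_2=0,\qquad\Delta_i=a_{i3}a_{34}a_{4i}-a_{3i}a_{43}a_{i4}.$$
Let $C_i$ be the section of $S$ by the plane $z_iz_3z_4$; it is smooth. The vanishing of $\Delta_i$ would mean that a conic touches $C_i$ at $z_i,z_3,z_4$, which is false for general points. Hence these solutions form a line, on which $s_1s_2\neq0$ away from 0. The space of all solutions has dimension $\geqslant2$, hence exactly 2.

The quadrics attached to $u_0$ form a net, which contains $q_3=X_1X_2$. On the plane of $C_i$, this net restricts to the pencil of conics with base scheme $2z_i+z_3+z_4\subset C_i$. So its base scheme is finite.

On that plane, $C=l_1q_1+l_2q_2$. The forms $l_1,l_2$ are thus independent there, and vanish at a point $r_i$ of $C_i$. The identity $q_1/q_2=-l_2/l_1$ on $C_i$ shows that $r_i\sim2z_i+z_3+z_4-H$. This is the point in the statement.

On the line $l_1=l_2=0$, we have $C=l_3X_1X_2$. This line is not in $S$, since $r_1$ is a general point. Hence the $l_i$ are independent, and $r(Z',u_0),r_1,r_2$ are collinear.

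\medskip
6.4. {\it Proof of Theorem $2$.}

\smallskip
By Proposition 3, it is enough to find a point of $S(k)$ whose class in $\Lambda_v$ is $t(x_v)$ for all $v\in\Sigma$. Choose general points $z_2,z_3,z_4\in S(k)$. After moving the $x_v$ slightly, we may assume that $(x_v,z_2,z_3,z_4)$ is general for each $v\in\Sigma$.

By (1.2), there is a class $\alpha\in H^1(k,T)$ with local components
$$\alpha_v=\Phi(x_v+z_2+z_3-h).$$
By Lemma 3 and (4.1), $\cY_\alpha$ has local points everywhere.

Let $\mathcal W$ be the $k$-variety of the $(y,\psi,u)$, where $y\in\cY_\alpha$ lies over $Z\in\cH$, and $\psi,u$ are as in 6.2 and 6.3. We keep only the open set where the $\psi$ and the $u$ form vector bundles, and where $r(Z',u)$ is defined. The map $\mathcal W\to\cY_\alpha$ is smooth, its non-empty fibers are rational, and $r$ is a $k$-morphism $\mathcal W\to S$.

Let $v\in\Sigma$ be finite, and take $z_1=x_v$. The point $Z_0$ lifts to $y_0\in\cY_\alpha(k_v)$, by (4.1). By Lemma 6, the image of $(y_0,\psi_0,u_0)$ under $r$ has class
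$$\sigma_v=(t(x_v)\circ g)\circ g',$$
where $g=z_3\circ z_4$ and $g'=r_2$ are points of $S(k)$ which do not depend on $v$. Let $U_v$ be the projection to $\cY_\alpha(k_v)$ of the set of points of $\mathcal W(k_v)$ with image in $\sigma_v$. It is an open neighborhood of $y_0$. By Lemma 5 and Theorem 4 (d), it satisfies the hypothesis of Theorem 5.

Theorem 5 gives a quadratic algebra $K$ and a point $y\in\cY_\alpha(K)$. By weak approximation in the fiber of $\mathcal W$ over $y$, we get a point of $S(K)$ whose two components at each finite $v\in\Sigma$ lie in $\sigma_v$. Composing it with $g'$ and then with $g$, we get $s\in S(K)$ with both components in $t(x_v)$.

Let $c\in S(k)$ be collinear with $s$ and its conjugate, and let $c'\in S(k)$ be collinear with $c,c$. By (6.1), $c'$ has class $t(x_v)$ at every $v\in\Sigma$, finite or not.

\medskip
6.5. {\it Proof of Theorem $3$.}

\smallskip
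We use Manin's structure theorem ([Ma 74], chap. II, \S\S11 and 13). With an origin in $t(\Lambda_v)$, the set $\Lambda_v$ is a commutative Moufang loop in which $x\circ y=-(x+y)$. It is the direct product of an $\mathbf F_2$-vector space $\Lambda'_v$ and a loop of exponent 3. The map $t$ is the projection onto the second factor. Thus $\Lambda'_v$ is the largest quotient of $(\Lambda_v,\circ)$ on which $t$ is constant, and $\mathrm{Aut}_k(S)$ acts linearly on it.

Let $\omega$ be a primitive cube root of 1, and assume first that $\omega\in k$. The group $D=\mu_3^4/\mu_3$ acts on $S$. Let $\sigma$ be $(\omega,1,1,1)$ or $(\omega,\omega,1,1)$, up to permutation. For general $x$, the points $x,\sigma x,\sigma^2x$ are collinear. Hence $1+\sigma+\sigma^2=0$ on $\Lambda'_v$.

A character of $D$ occurring in $\Lambda'_v\otimes\bar{\mathbf F}_2$ is therefore a vector $(n_1,\dots,n_4)$ of $(\Z/3\Z)^4$, with sum 0, such that $n_i\neq0$ and $n_i+n_j\neq0$ for $i\neq j$. These inequalities force the $n_i$ to be equal, and then their sum is not 0. Hence $\Lambda'_v=0$, and $t$ is the identity. Theorem 3 now follows from Theorem 2 and Proposition 3.

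Assume $\omega\notin k$, and put $K=k(\omega)$ and $\sigma=(\omega,1,1,1)$. Let $(x_v)\in S(\A_k)^{\Br}$; we may assume that the coordinates of $x_v$ are non-zero for $v\in\Sigma$. By corestriction, $(x_v)$ belongs to $S(\A_K)^{\Br}$, and so does $(\sigma x_v)$. By the first case, there is $s\in S(K)$ close to $\sigma x_v$ in $S(K\otimes k_v)$ for $v\in\Sigma$. Its conjugate is close to $\sigma^2x_v$. The third point of the line joining them is in $S(k)$, and is close to $x_v$.

\medskip
6.6. {\it Questions.}

\smallskip
Two parts of the conjectures of Colliot-Th\'el\`ene and Sansuc on cubic surfaces are not reached here. The first is the existence of a zero-cycle of degree 1 when there is no Brauer-Manin obstruction; by [AS 26], this would give a rational point. Our cycles have degree 12, and we do not know a substitute for Theorem 4 in a degree prime to 3. The second is weak approximation in the groups $\Lambda'_v$ for an arbitrary cubic surface with a rational point. The constructions of \S6 all involve a factor 2.

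\vspace{5mm}
\begin{center}{\sc Appendix - The closure of the rational points}\end{center}

We prove Proposition 3. The closure of $S(k)$ was studied, with related methods, by Swinnerton-Dyer [Sw 01].

\medskip
\n{\bf A.1.} {\it Definition of the equivalence relation.}

\smallskip
Call $K/k$ a {\it tower} if it is obtained by finitely many successive quadratic extensions, possibly none, and if every place of $\Sigma$ splits completely in it. Let $\Sigma_K$ be the set of places of $K$ above $\Sigma$; we have $K_w=k_v$ if $w$ is above $v$. Let $G_K$ be the closure of $S(K)$ in $\prod_{w\in\Sigma_K}S(K_w)$.

For $x,x'\in S(k_v)$, write $x\approx x'$ if the following holds for every tower $K$ and every $w$ above $v$: of two families which differ only at $w$, where their components are $x$ and $x'$, either both or neither belong to $G_K$. This is an equivalence relation, invariant under $\mathrm{Aut}_k(S)$. Each $G_K$ is a union of products of classes.

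\medskip
\n{\bf A.2.} {\it The classes are open.}

\smallskip
Call a collinear triple {\it transversal} if its points are distinct and its line is not in $S$. By continuity, if three families are transversal at each place, and two of them are in $G_K$, so is the third.

Since $S$ is $k$-unirational, weak approximation on $\PP^2$ gives non-empty open sets $O_v\subset S(k_v)$ such that, for every tower $K$, the set $G_K$ contains all the families whose components lie in the $O_v$.

Let $x\in S(k_v)$. Choose a transversal triple $(x,g,y)$ with $g\in O_v$. If $x'$ is close to $x$, there is a transversal triple $(x',g',y)$ with $g'\in O_v$. Let $\xi\in G_K$ have component $x$ at $w$. Choose a family $\gamma$ with components in the $O_v$, with $\gamma_w=g$, and general with respect to $\xi$ at the other places. The third family $\eta$ collinear with $\xi$ and $\gamma$ is in $G_K$. Now replace $g$ by $g'$ in $\gamma$, and compose with $\eta$. We find that $\xi$, with $x$ replaced by $x'$, is in $G_K$. The argument is symmetric, so $x\approx x'$.

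Thus the classes are open, and $G_K$ is open and closed. We deduce:

\smallskip
(A1) {\it If three families are collinear at each place, and two of them are in $G_K$, so is the third.}

\smallskip
\n Indeed, the variety of the collinear triples, together with their line, is smooth of dimension 4. Where the line is not in $S$, it is open in the blow-up of $S\times S$ along the diagonal. Where the line is in $S$, smoothness holds because the 27 lines are simple zeros of the section $\ell\mapsto C|_\ell$ over the Grassmannian. The transversal triples form a dense open subset. So every collinear triple over a local field is a limit of transversal ones, and (A1) follows.

\medskip
\n{\bf A.3.} {\it The relation is admissible.}

\smallskip
Let $(x,a,z)$ and $(x',a,z')$ be collinear triples of $S(k_v)$, with $x\approx x'$. It is enough to show that $z\approx z'$. Let $\zeta\in G_K$ have component $z$ at $w$, and let $\zeta'$ be obtained by replacing it by $z'$. We must show that $\zeta'\in G_K$.

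Choose $g\in S(K)$ such that the line $ga$ is transversal. By weak approximation, there is a $K$-line through $g$ which is close to $ga$ at $w$, and which meets $S$ in three distinct local points at every place of $\Sigma_K$. Its two residual points are defined over a tower $K'$ of degree 2 over $K$. (If they are $K$-rational, take any such $K'$.) One of them is equivalent to $a$ at a place $w'$ above $w$. Hence there is $\eta\in G_{K'}$ with $\eta_{w'}=a$.

View $\zeta$ as an element of $G_{K'}$. Choose a family $\xi$ collinear with $\eta$ and $\zeta$, with $\xi_{w'}=x$. By (A1), it is in $G_{K'}$. It remains there when $x$ is replaced by $x'$. By (A1) again, the family $\zeta''$, obtained from $\zeta$ by putting $z'$ at the single place $w'$, is in $G_{K'}$.

Choose $s\in S(K')$ equivalent to $\zeta''$ at each place, and $c\in S(K)$ collinear with $s$ and its conjugate. The components of $s$ can be arranged in two families indexed by $\Sigma_K$, one equivalent to $\zeta$ and the other to $\zeta'$. These two families are collinear with $c$. The first one is in $G_K$, and so is $c$. By (A1), the second one is in $G_K$. Hence $\zeta'\in G_K$.

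\newpage
\begin{center}{\bf Bibliography}\end{center}

\n[AS 26] V. Alexeev \& S. Schreieder, {\it Two proofs of the Cassels-Swinnerton-Dyer conjecture for cubic surfaces}, arXiv:2609.15930.

\n[Bl 81] S. Bloch, {\it On the Chow groups of certain rational surfaces}, Ann. Sci. E.N.S. 14 (1981), 41-59.

\n[BS 19] E. Bayer-Fluckiger \& J-P. Serre, {\it Lines on cubic surfaces, Witt invariants and Stiefel-Whitney classes}, arXiv preprint, September 2019.

\n[CH 12] M. Casanellas \& R. Hartshorne, {\it Stable Ulrich bundles}, arXiv:1102.0878.

\n[CS 81] J-L. Colliot-Th\'el\`ene \& J-J. Sansuc, {\it On the Chow groups of certain rational surfaces: a sequel to a paper of S. Bloch}, Duke Math. J. 48 (1981), 421-447.

\n[CT 83] J-L. Colliot-Th\'el\`ene, {\it Hilbert's Theorem 90 for $K_2$, with application to the Chow groups of rational surfaces}, Invent. math. 71 (1983), 1-20.

\n[DD 12] M. Domokos \& V. Drensky, {\it Defining relation for semi-invariants of three by three matrix triples}, arXiv:1101.3178.

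\n[Do 12] I.V. Dolgachev, {\it Classical Algebraic Geometry: a modern view}, Cambridge Univ. Press, 2012.

\n[Ha 68] G. Harder, {\it Bericht \"uber neuere Resultate der Galoiskohomologie halbeinfacher Gruppen}, Jber. D.M.V. 70 (1968), 182-216.

\n[HW 16] Y. Harpaz \& O. Wittenberg, {\it On the fibration method for zero-cycles and rational points}, Ann. of Math. 183 (2016), 229-295.

\n[KM 76] F. Knudsen \& D. Mumford, {\it The projectivity of the moduli space of stable curves I}, Math. Scand. 39 (1976), 19-55.

\n[Ko 02] J. Koll\'ar, {\it Unirationality of cubic hypersurfaces}, J. Inst. Math. Jussieu 1 (2002), 467-476.

\n[Li 13] Y. Liang, {\it Arithmetic of $0$-cycles on varieties defined over number fields}, Ann. Sci. E.N.S. 46 (2013), 35-56.

\n[Ma 74] Y. Manin, {\it Cubic Forms}, North-Holland, 1974; second edition, 1986.

\n[OSS 80] C. Okonek, M. Schneider \& H. Spindler, {\it Vector Bundles on Complex Projective Spaces}, Birkh\"auser, 1980.

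\n[Sa 88] P. Salberger, {\it Zero-cycles on rational surfaces over number fields}, Invent. math. 91 (1988), 505-524.

\n[SeS 07] V. Serganova \& A. Skorobogatov, {\it Del Pezzo surfaces and representation theory}, Algebra Number Theory 1 (2007), 393-419.

\n[Sk 90] A. Skorobogatov, {\it On the fibration method for proving the Hasse principle and weak approximation}, Progr. Math. 91 (1990), 205-219.

\n[SS 91] P. Salberger \& A. Skorobogatov, {\it Weak approximation for surfaces defined by two quadratic forms}, Duke Math. J. 63 (1991), 517-536.

\n[Sw 01] P. Swinnerton-Dyer, {\it Weak approximation and $R$-equivalence on cubic surfaces}, Progr. Math. 199 (2001), 357-404.

\n[Vo 25] C. Voisin, {\it Rank $2$ vector bundles and degrees of points of del Pezzo surfaces}, preprint, 2025.

\end{document}
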